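\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bF}{\mathbf F}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{Mapping degree and finiteness of homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a closed oriented manifold $M$ of any dimension and a finite group $\pi$, we show that the closed manifolds with fundamental group $\pi$ which receive a degree-one map from $M$ have only finitely many homotopy types. The statement fails for every infinite finitely presented group $\pi$. If all nonzero degrees are allowed, the simply connected targets still have finitely many real homotopy types. The proof adapts the rigidity argument for the volume of representations to the situation where the target group varies.
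\end{abstract}
\maketitle

\section{Introduction}

Let $M$ and $N$ be closed, connected, oriented, smooth manifolds of the same dimension. One says that $M$ \emph{dominates} $N$ if there is a map $M\to N$ of nonzero degree, and that $M$ \emph{$1$--dominates} $N$ if there is a map of degree one. Y.~Rong asked whether a closed $3$--manifold $1$--dominates only finitely many $3$--manifolds \cite[Problem 3.100(B)]{Ki}. This was confirmed for hyperbolic targets by Soma \cite{So}, for geometric targets by Wang--Zhou \cite{WZ}, and in general by Liu \cite{Li}, after work of Boileau--Rubinstein--Wang \cite{BRW}.

Much less is known about the same question in higher dimensions. The homology of $N$ is a direct summand of the homology of $M$. This gives finiteness for any class of targets in which homology determines the homotopy type up to finite ambiguity, such as simply connected $4$--manifolds (see Duan--Wang \cite{DW}) or $5$--manifolds. That reasoning stops in dimension $6$. For every integer $k$ there is a simply connected manifold with the homology of $\C P^3$ whose generator $x\in H^2$ has $x^3=k$ \cite{Wa1}, and $x$ could pull back to any of infinitely many classes of $M$. A related finiteness problem for cubic forms was solved by Cascini--Tasin \cite{CT} under the assumption of nonzero discriminant. To our knowledge, the question has remained open for simply connected targets in every dimension $n\geq 6$.

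In this paper we determine for which fundamental groups of the target the higher dimensional form of Rong's question has a positive answer. All closed manifolds below are connected, oriented and smooth.

\begin{theorem}\label{main}
Let $\pi$ be a finitely presented group.
\begin{enumerate}
\item If $\pi$ is finite, then every closed manifold $1$--dominates only finitely many homotopy types of closed manifolds with fundamental group $\pi$.
\item If $\pi$ is infinite, then some closed $8$--manifold $1$--dominates infinitely many homotopy types of closed manifolds with fundamental group $\pi$.
\end{enumerate}
\end{theorem}

There is no assumption on the dominating manifold in the first statement. Homotopy type cannot be replaced with homeomorphism type, since infinitely many manifolds with different Pontryagin classes are homotopy equivalent to $\C P^3$ \cite{Wa1}. The examples for the second statement become diffeomorphic after connected sum with $S^4\times S^4$. Infinite families of stably diffeomorphic, homotopy inequivalent manifolds were first found by Conway--Crowley--Powell--Sixt \cite{CCPS}, with $\pi=\Z$.

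The proof of the first statement also applies to some aspherical targets, and extends the Nil case of \cite{WZ} to all dimensions:

\begin{theorem}\label{main-nil}
Every closed manifold $1$--dominates only finitely many infranilmanifolds, up to diffeomorphism.
\end{theorem}

The restriction on the degree is necessary, as a sphere dominates every simply connected rational homology sphere of its dimension. For arbitrary degrees, finiteness survives over the real numbers. By the \emph{real homotopy type} of a simply connected space we mean the isomorphism class of its Sullivan minimal model over $\R$.

\begin{theorem}\label{main-real}
Let $X$ be a finite connected complex. The simply connected closed manifolds $N$ which admit a map $X\to N$ that is nonzero on $H_{\dim N}(-;\Q)$ have only finitely many real homotopy types. In particular, this holds for the simply connected manifolds dominated by a given closed manifold.
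\end{theorem}

The cohomological version of this theorem is elementary (Proposition \ref{subalgebras}). It applies to two classes of manifolds whose real cohomology ring is known to embed in the exterior algebra $\wedge^*\R^n$. These are the manifolds with a metric for which products of harmonic forms are harmonic \cite{Kot}, called \emph{geometrically formal}, and those which receive a nonconstant quasiregular map from $\R^n$ \cite{HP}, called \emph{quasiregularly elliptic}.

\begin{corollary}\label{main-elliptic}
In each dimension, the closed manifolds that are geometrically formal or quasiregularly elliptic have only finitely many real cohomology rings.
\end{corollary}

Let us explain where the method comes from. Derbez--Liu--Sun--Wang \cite{DLSW}, extending Brooks--Goldman \cite{BG}, prove that the volume takes finitely many values on the variety of representations of $\pi_1(M)$ in a fixed semisimple Lie group. They show that its derivative along a path factors through a twisted cohomology group which vanishes, and then they use that a real algebraic set has finitely many components. This bounds the degrees of maps to a \emph{fixed} target. We run the same argument on a variety whose points record the target as well as the representation. The derivative of the target along a path is a cocycle with adjoint coefficients, and the derivative of the representation shows that it becomes a coboundary on $M$. The cohomology group in question need not vanish, but a map of nonzero degree is injective on it. So the target is constant on every component.

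Two further ideas are borrowed. The passage from homotopy types to orbits of arithmetic groups is due to Sullivan \cite{Su} and Wilkerson \cite{Wi}, and we follow the latter in using nilpotent simplicial groups. The splitting of modules induced by a map of nonzero degree was exploited by Milivojevi\'c--Stelzig--Zoller \cite{MSZ} to show that formality passes to the target. We also mention that the analogue of Theorem \ref{main} (1) for homotopy retracts of a polyhedron with finite fundamental group is a theorem of Ko\l odziejczyk \cite{Ko}.

Section \ref{Sec-model} presents the argument in its simplest form. Its core in general is Proposition \ref{rigidity}. The finiteness theorems are assembled in Section \ref{Sec-finiteness}, and the examples are constructed in Section \ref{Sec-infinite}.

\tableofcontents

\section{Subalgebras with duality}\label{Sec-model}

In this preliminary section we treat cohomology rings. We use the following standard fact; see \cite{Wh} and \cite[Chapters 2 and 8]{BCR}.

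\begin{theorem}\label{Whitney}
A real algebraic set has finitely many connected components. Any two points of a component are joined in it by a piecewise $C^1$ path.
\end{theorem}

\begin{proposition}\label{subalgebras}
A finite dimensional graded-commutative real algebra $A$ contains only finitely many isomorphism classes of graded subalgebras that satisfy Poincar\'e duality.
\end{proposition}

\begin{proof}
Let $B$ be such a subalgebra, with top degree $n$. Choose a linear functional $\lambda$ on $A$ which is nonzero on $B^n$ and vanishes outside degree $n$. By duality, $\{a\in A:\lambda(aB)=0\}$ is a graded complement of $B$. It is stable under multiplication by $B$ on either side.

We may fix the graded vector space $V$ underlying $B$. Then $B$ gives a point of the real algebraic set of triples of graded linear maps $\mu\colon V\otimes V\to V$, $\iota\colon V\to A$, $r\colon A\to V$ such that
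$$\iota\mu(x,y)=\iota x\cdot\iota y,\quad r\iota=\mathrm{id},\quad r(a\cdot\iota y)=\mu(ra,y),\quad r(\iota x\cdot a)=\mu(x,ra).$$
Along a $C^1$ path in this set, differentiate the first equation and apply $r$. With $\theta=r\dot\iota$, the result is
$$\dot\mu(x,y)=\mu(\theta x,y)+\mu(x,\theta y)-\theta\mu(x,y).$$
Let $g_t$ be the graded automorphisms of $V$ that solve $\dot g=-\theta g$ with $g_0=\mathrm{id}$. Then $g_t^{-1}\mu_t(g_tx,g_ty)$ has derivative zero. So the isomorphism class of $(V,\mu)$ is constant along the path, and Theorem \ref{Whitney} finishes the proof.
\end{proof}

Taking $A=\wedge^*\R^n$ gives Corollary \ref{main-elliptic}.

\section{Simplicial groups and splittings}\label{Sec-splitting}

In this section we find the analogue of the retraction $r$ for homotopy types.

\subsection{Free simplicial groups}
A simplicial group $G$ is \emph{free} if the groups $G_k$ are free, with bases preserved by the degeneracies. Write $BG$ for its classifying space. By Kan \cite{Ka}, a CW complex with one vertex is homotopy equivalent to $BG$ for a free $G$ which has one nondegenerate generator $x$ of degree $k$ for each $(k+1)$--cell, and $d_ix=1$ for $i>0$. Every based map between such complexes is represented by a simplicial homomorphism.

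The \emph{$m$--truncation} of $G$ is the finite diagram formed by $G_0,\dots,G_m$ and the simplicial operators between them. It determines the $m$--coskeleton of $G$, and hence the Postnikov section $P_m(BG)$.

We write $\gamma_c$ for the lower central series, with $\gamma_1G=G$. The following is Curtis's connectivity theorem \cite{Cu}.

\begin{theorem}\label{Curtis}
If $G$ is a connected simplicial group and every $G_k$ is free, then $\pi_i(\gamma_cG)=0$ for $i<\log_2c$.
\end{theorem}

It is usually stated for free simplicial groups. The form above follows by taking a free replacement. Indeed, a weak equivalence between degreewise free simplicial groups induces one on the abelianizations, hence on their Lie powers $\gamma_j/\gamma_{j+1}$, and hence on $\gamma_c$.

\begin{lemma}\label{models}
Fix a finite connected complex $X$, a finite group $\pi$, and integers $r,m$. Let $K$ be a complex with a connected regular $\pi$--cover that is homotopy equivalent to a complex with one vertex and at most $r$ cells. Then every $\pi_1$--surjective map $X\to K$ is represented by a degreewise surjective homomorphism $u\colon E\to G$ of free simplicial groups with the following property. The ranks of $G_0,\dots,G_m$ are bounded, and the $m$--truncation of $E$ lies in a finite list of diagrams of finitely generated free groups, in terms of $X,\pi,r,m$ only.
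\end{lemma}

\begin{proof}
The cover is the homotopy fiber of a map $K\to B\pi$, and $B\pi$ has a model with one vertex and finitely many cells in each dimension. So $K$ has a CW model whose cells are indexed by pairs of cells of the base and the fiber. Let $G$ be Kan's model of this complex. Its number of generators in each degree is bounded. Start with a fixed finitely generated model $E$ of $X$ and a homomorphism $u$ that represents the map.

Suppose that $g\in G_k$, with $k\geq1$, has $d_ig=1$ for all $i>0$. We can adjoin to $E$ generators $y,y'$ of degrees $k,k-1$, with $d_0y=y'$ and all other faces trivial, and put $u(y)=g$ and $u(y')=d_0g$. This wedges a disk onto $X$. Do this for every nondegenerate generator $g$ of positive degree. For each generator $x$ of $G_0$, do it also for some $g\in G_1$ with $d_1g=1$ and $d_0g\in x\,u(E_0)$, which exists by $\pi_1$--surjectivity. Now $u$ is surjective. The $m$--truncation of $E$ depends only on the numbers of pairs adjoined with $k=1,\dots,m+1$, and these are bounded.
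\end{proof}

\subsection{Twisted cohomology}
Let $\Bbbk$ be $\Z$ or $\Q$. Denote by $\mathsf D(G)$ the derived category of differential graded modules over the normalized chain algebra of $\Bbbk G$. Normalization embeds the homotopy category of simplicial $\Bbbk G$--modules in $\mathsf D(G)$ as a full subcategory \cite{SS}. For $L\in\mathsf D(G)$, put
$$H^j(G;L)=\Hom_{\mathsf D(G)}(\Bbbk,L[j]),\qquad H_j(G;L)=H_j(\Bbbk\otimes^{\mathbb L}_{\Bbbk G}L).$$
For $a\in H^j(G;L)$ and $z\in H_n(G;\Bbbk)$, let $a\cap z\in H_{n-j}(G;L)$ be the image of $z$ under the map induced by $a$. When $L$ is a $\Bbbk\pi_0(G)$--module in degree zero, these are the usual cohomology, homology and (up to sign) cap product of $BG$ with local coefficients.

Say that a finite complex $K$ is a \emph{Poincar\'e complex over $\Bbbk$}, with fundamental class $[K]\in H_n(K;\Bbbk)$, if cap product with $[K]$ is an isomorphism for all $\Bbbk\pi_1(K)$--modules of coefficients.

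\begin{lemma}\label{injective}
Let $u\colon E\to G$ be a homomorphism of simplicial groups. Suppose that $BG$ is homotopy equivalent to a Poincar\'e complex $K$ over $\Bbbk$, and that $[K]=u_*z$ for some $z\in H_n(E;\Bbbk)$. Then $u^*\colon H^j(G;L)\to H^j(E;L)$ is injective for every $L$ whose homology is bounded below.
\end{lemma}

\begin{proof}
By naturality, $u_*(u^*a\cap z)=a\cap[K]$. So it suffices to show that $\cap[K]\colon H^j(G;L)\to H_{n-j}(G;L)$ is bijective. This is the hypothesis if $L$ has homology in one degree. By truncation and the five lemma it holds if $L$ has homology in finitely many degrees. As $K$ is finite, $\Bbbk$ is built in $\mathsf D(G)$ from finitely many shifts of $\Bbbk G$. Hence for fixed $j$ neither group changes when the homology of $L$ above a large degree is discarded.
\end{proof}

\subsection{Split homomorphisms}
Write $I_G\subset\Z G$ for the augmentation ideal. If $G$ is a free group with basis $\{x\}$, then $I_G$ is a free left $\Z G$--module with basis $\{x-1\}$. For any group $G$, crossed homomorphisms from $G$ to a module correspond to module maps from $I_G$.

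\begin{definition}
A morphism $u\colon E\to G$ of diagrams of groups is \emph{$\Bbbk$--split} if the map
$$p\colon \Bbbk G\otimes_{\Z E}I_E\to \Bbbk\otimes I_G,\qquad g\otimes(h-1)\mapsto g(u(h)-1),$$
has a $\Bbbk G$--linear section which commutes with all arrows of the diagram.
\end{definition}

\begin{proposition}\label{splitting}
Under the hypotheses of Lemma \ref{injective}, suppose also that $G$ is free and $u$ is degreewise surjective. Then $u$ is $\Bbbk$--split.
\end{proposition}

\begin{proof}
In this proof all augmentation ideals are tensored with $\Bbbk$. The simplicial module $I_G$ is free, hence cofibrant. The map $p$ is surjective, hence a fibration. So a section of $p$ in the homotopy category can be replaced by an actual section. Let $L=\ker p$, and let $o\colon I_G\to L[1]$ be the connecting morphism in $\mathsf D(G)$. We have $o\circ p=0$, and we must show that $o=0$.

The triangle $I_G\to\Bbbk G\to\Bbbk\to I_G[1]$ gives a map
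$$\Hom(I_G,L[1])\to H^2(G;L).$$
It is injective, because $\Hom(\Bbbk G,L[1])=H_{-1}(L)=0$. The image of $o$ restricts on $E$ to the composite
$$\Bbbk\to I_E[1]\to I_G[1]\to L[2].$$
This vanishes, since $I_E\to I_G$ factors through $p$. By Lemma \ref{injective}, $o=0$.
\end{proof}

\section{Rigidity of targets}\label{Sec-rigidity}

In this section we place the split morphisms with a given source in an algebraic variety, and we show that the target does not deform along it. Fix a finite group $\pi$ and an integer $c\geq2$. Let $\K$ be $\R$ or $\C$. A subscript $\K$ denotes extension of scalars.

\subsection{Algebraic hulls}
Let $F$ be a finitely generated free group with an epimorphism to $\pi$. Let $F'$ be its kernel, and let $J$ be the kernel of $\Z F\to\Z\pi$. Put
$$R=\Z F/J^c,\qquad \bar R=\Z F/J^{c-1},\qquad \Omega=I_F/J^{c-1}I_F=\bar R\otimes_{\Z F}I_F.$$
Since $J^c=I_{F'}^c\,\Z F$, the theorems of Magnus for the free group $F'$ show that these are free abelian of finite rank, and that the image of $F$ in $R^\times$ is $\bar F=F/\gamma_cF'$. Note that $\Omega$ is a quotient of the augmentation ideal of $R$.

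Let $\bF$ be the Zariski closure of $\bar F$ in $R_\C^\times$. It is an algebraic group over $\Q$ with component group $\pi$. Its identity component is the Malcev completion of $F'/\gamma_cF'$. Denote its rational Lie algebra by $\fu\subset (J/J^c)_\Q$. The adjoint action of $F$ on $\fu$ is killed by $J^{c-1}$, so $\fu$ is an $\bar R$--module. By Zariski density, every $g\in\bF(\K)\subset R_\K$ acts on the module $\fu_\K$ as $\mathrm{Ad}(g)$.

Given two such groups $F_1,F_2$, call an algebra homomorphism $\phi\colon R_{1,\K}\to R_{2,\K}$ \emph{admissible} if it commutes with the projections to $\K\pi$ and takes $\bF_1$ into $\bF_2$. These are polynomial conditions over $\Q$. An admissible homomorphism induces compatible maps on $\bar R_\K$, $\Omega_\K$ and $\fu_\K$, also denoted by $\phi$. Every homomorphism $F_1\to\bF_2(\K)$ over $\pi$ extends uniquely to an admissible one, since its linear extension takes $J_1$ into $(J_2/J_2^c)_\K$.

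The admissible automorphisms form an algebraic $\Q$--subgroup $\bA_F$ of $\mathrm{GL}(R_\C)$. Let $\bA_F(\Z)$ be the stabilizer of $R$.

\begin{lemma}\label{stabilizer}
The subgroup of $\bA_F(\Z)$ that preserves $\bar F$ has finite index.
\end{lemma}

\begin{proof}
The group $\bA_F(\Z)$ acts by automorphisms on $\bF\cap R^\times$. The integer points of a unipotent group are finitely generated, and any Zariski dense subgroup of them has finite index. So $\bF\cap R^\times$ is finitely generated and contains $\bar F$ with finite index. It has only finitely many subgroups of that index.
\end{proof}

\subsection{The variety of split morphisms}\label{Subsec-variety}
Fix a finite category, and a diagram $E$ of finitely generated free groups over $\pi$ indexed by it. For each object $k$, fix also a finitely generated free group $F_k$ with an epimorphism to $\pi$. No maps between the $F_k$ are given. Put $\bA=\prod_k\bA_{F_k}$.

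Let $S(\K)$ be the set of triples $(\phi,u,\sigma)$ of the following kind, where $\alpha\colon j\to k$ runs over the arrows of the category.
\begin{enumerate}
\item The $\phi_\alpha\colon R_{j,\K}\to R_{k,\K}$ are admissible homomorphisms, functorial in $\alpha$.
\item The $u_k\colon E_k\to\bF_k(\K)$ are representations over $\pi$, and
\begin{equation}\label{natural}
\phi_\alpha(u_j(h))=u_k(\alpha h)\qquad(h\in E_j).
\end{equation}
\item The $\sigma_k\colon\Omega_{k,\K}\to P_k$ are $\bar R_{k,\K}$--linear, and
\begin{equation}\label{section}
p_k\sigma_k=\mathrm{id},\qquad P_\alpha\sigma_j=\sigma_k\phi_\alpha.
\end{equation}
\end{enumerate}
Here $P_k=\bar R_{k,\K}\otimes_{\Z E_k}I_{E_k}$ is formed by means of $u_k$, and
$$p_k(r\otimes(h-1))=r(u_k(h)-1),\qquad P_\alpha(r\otimes(h-1))=\phi_\alpha(r)\otimes(\alpha h-1).$$

A basis of $E_k$ identifies $P_k$ with a free $\bar R_{k,\K}$--module that does not depend on $u$. We take as coordinates the entries of $\phi_\alpha$, of $\sigma_k$, and of the images of the basis under $u_k$, with respect to integral bases. The matrix of $P_\alpha$ is obtained by applying $u_k$ to fixed Fox derivatives. So all conditions are polynomial, and $S$ is a closed subvariety of an affine space over $\Q$.

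Suppose that $G$ is a diagram over $\pi$ with $G_k=F_k$, and that $u\colon E\to G$ is a $\Bbbk$--split morphism over $\pi$. Reducing the section modulo $J^{c-1}$, we obtain a point of $S$ with coordinates in $\Bbbk$.

\subsection{Derivative along paths}
The group $\bA$ acts on the families $\phi$ by $(a\cdot\phi)_\alpha=a_k\phi_\alpha a_j^{-1}$.

\begin{proposition}\label{rigidity}
On every connected component of $S(\K)$, the family $\phi$ stays in a single orbit of $\bA(\K)$.
\end{proposition}

\begin{proof}
By Theorem \ref{Whitney} it suffices to consider a $C^1$ path in $S(\K)$. We suppress its parameter $t$. The expressions
$$\zeta_k(h)=\dot u_k(h)\,u_k(h)^{-1},\qquad \kappa_\alpha(g)=\dot\phi_\alpha(g)\,\phi_\alpha(g)^{-1}$$
define crossed homomorphisms from $E_k$ and from $\bF_j(\K)$ to $\fu_{k,\K}$. The first corresponds to a linear map $\zeta_k\colon P_k\to\fu_{k,\K}$. The restriction of the second to $F_j$ corresponds to a $\phi_\alpha$--semilinear map $\kappa_\alpha\colon\Omega_{j,\K}\to\fu_{k,\K}$. By Zariski density, this map takes $g-1$ to $\kappa_\alpha(g)$ for all $g\in\bF_j(\K)$.

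Differentiating \eqref{natural} gives
$$\kappa_\alpha(u_j(h))+\phi_\alpha(\zeta_j(h))=\zeta_k(\alpha h).$$
The elements $1\otimes(h-1)$ generate $P_j$, so this says that $\kappa_\alpha p_j+\phi_\alpha\zeta_j=\zeta_kP_\alpha$. Compose with $\sigma_j$ and use \eqref{section}. With $\theta_k=\zeta_k\sigma_k\colon\Omega_{k,\K}\to\fu_{k,\K}$, we obtain
\begin{equation}\label{coboundary}
\kappa_\alpha=\theta_k\phi_\alpha-\phi_\alpha\theta_j.
\end{equation}

Consider the admissible endomorphisms of $R_{k,\K}$ which send each free generator $x$ of $F_k$ to $\exp(s\,\theta_k(x-1))\,x$. They are automorphisms for small $s$. Their derivative $\Theta_k$ at $s=0$ therefore lies in the Lie algebra of $\bA_{F_k}(\K)$, and it depends continuously on $t$. The crossed homomorphisms $\Theta_k(g)g^{-1}$ and $\theta_k(g-1)$ agree on the generators. Hence they agree on $F_k$, and by density on $\bF_k(\K)$.

Now evaluate \eqref{coboundary} at $g-1$ and multiply on the right by $\phi_\alpha(g)$. Since $F_j$ spans $R_{j,\K}$, the result is
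$$\dot\phi_\alpha=\Theta_k\phi_\alpha-\phi_\alpha\Theta_j.$$
The solution of the linear equation $\dot a_k=\Theta_ka_k$ with $a_k(0)=\mathrm{id}$ stays in $\bA_{F_k}(\K)$, and $a_k^{-1}\phi_\alpha a_j$ has derivative zero. Thus $\phi(t)=a(t)\cdot\phi(0)$.
\end{proof}

\section{Integral points}\label{Sec-integral}

In this section we pass from complex orbits to integral ones. It is important that Proposition \ref{rigidity} holds at every point of a component, singular points included. The orbits of $\bA$ need not be closed, and a family that degenerated to the boundary of an orbit could contain infinitely many integral types.

We need two finiteness theorems. The first is due to Borel \cite[Theorem 5.1]{Bo}, and the second is \cite[Proposition 5.1]{GM}.

\begin{theorem}\label{arithmetic}\
\begin{enumerate}
\item For any algebraic $\Q$--subgroup $\bB$ of $\mathrm{GL}_d$, the set $\bB(\Q)\backslash\bB(\mathbb A_f)/\bB(\widehat\Z)$ is finite, where $\mathbb A_f$ denotes the finite adeles.
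\item For any flat affine group scheme $\bB$ of finite type over $\Z[1/D]$, there are finitely many isomorphism classes of $\bB$--torsors over $\Z[1/D]$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{orbits}
Let $\bA$ be an algebraic $\Q$--subgroup of $\mathrm{GL}_d$, and let $O=\bA/\bB$ for a $\Q$--subgroup $\bB$. Let $Y$ be a closed $\Q$--subvariety of an affine space, and $\psi\colon Y\to O$ a morphism over $\Q$. Then $\psi(Y(\Z))$ meets only finitely many orbits of $\bA(\Z)$.
\end{lemma}

\begin{proof}
For a suitable $D$, the groups, the $\bB$--torsor $\bA\to O$ and the morphism $\psi$ have flat models over $\mathcal O=\Z[1/D]$. Two points of $O(\mathcal O)$ lie in the same $\bA(\mathcal O)$--orbit if their fibers in $\bA$ are isomorphic torsors. By Theorem \ref{arithmetic} (2), there are finitely many such orbits.

Put $\Q_D=\prod_{p|D}\Q_p$ and $\Z_D=\prod_{p|D}\Z_p$. The set $\psi(Y(\Z_D))$ is compact. The orbits of $\bA(\Z_D)$ in $O(\Q_D)$ are open, because orbit maps are submersions. So $\psi(Y(\Z))$ meets finitely many of these orbits as well.

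It remains to fix $o\in O(\Q)$ and consider the points of the form $y=ao=ko$ with $a\in\bA(\mathcal O)$ and $k\in\bA(\Z_D)$. Let $\bB_o$ be the stabilizer of $o$. The element $a^{-1}k$ defines a class in
$$\bB_o(\mathcal O)\backslash\bB_o(\Q_D)/\bB_o(\Z_D).$$
This set is finite, as it injects into the set of Theorem \ref{arithmetic} (1) for $\bB_o$. Suppose that $y'=a'o=k'o$ gives the same class, say $a'^{-1}k'=b\,a^{-1}k\,l$. Then
$$a'ba^{-1}=k'l^{-1}k^{-1}\in\bA(\mathcal O)\cap\bA(\Z_D)=\bA(\Z),$$
and this element takes $y$ to $y'$.
\end{proof}

\begin{proposition}\label{diagrams}
Fix $\pi$, $c$, $E$ and the groups $F_k$ as in Subsection \ref{Subsec-variety}. Consider the diagrams $G$ over $\pi$ with $G_k=F_k$ that receive a $\Bbbk$--split morphism from $E$ over $\pi$. Write $G'=\ker(G\to\pi)$.
\begin{enumerate}
\item For $\Bbbk=\Q$, the diagrams of real Malcev Lie algebras of $G'/\gamma_cG'$ fall into finitely many isomorphism classes.
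\item For $\Bbbk=\Z$, the diagrams of groups $G/\gamma_cG'$ fall into finitely many isomorphism classes.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (1) follows from Theorem \ref{Whitney} and Proposition \ref{rigidity} with $\K=\R$.

For (2), the same results with $\K=\C$ show that the projection $\psi(\phi,u,\sigma)=\phi$ takes $S(\C)$ into finitely many orbits. Let $O$ be one that meets $\psi(S(\Z))$. It is a locally closed $\Q$--subvariety of the form $\bA/\bB$. The preimage $Y=\psi^{-1}(O)$ is defined over $\Q$, and it is a union of connected components of $S(\C)$. So $Y$ is closed, and with its reduced structure it maps to $O$ by a morphism. By Lemma \ref{orbits}, $\psi(S(\Z))$ meets finitely many orbits of $\bA(\Z)$. By Lemma \ref{stabilizer}, the same holds for the subgroup that preserves every $\bar F_k$. An element of this subgroup which carries one family $\phi$ to another restricts to an isomorphism between the corresponding diagrams $G/\gamma_cG'$.
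\end{proof}

\section{Finiteness of targets}\label{Sec-finiteness}

In this section we combine the preceding results. The first two theorems share the following step.

\begin{proposition}\label{summary}
Fix a closed manifold $M$, a finite group $\pi$, and integers $r,m$ and $c\geq2$. Consider the closed manifolds $N$ that are $1$--dominated by $M$ and have a connected regular $\pi$--cover homotopy equivalent to a complex with one vertex and at most $r$ cells. They have free simplicial models $G$ for which the $m$--truncations of $G/\gamma_cG'$ fall into finitely many isomorphism classes, where $G'=\ker(G\to\pi)$.
\end{proposition}

\begin{proof}
A map of degree one is $\pi_1$--surjective. Represent it by $u\colon E\to G$ as in Lemma \ref{models}. By Proposition \ref{splitting}, $u$ is $\Z$--split, and so is its $m$--truncation. There are finitely many possibilities for the truncation of $E$ and for the groups $G_0,\dots,G_m$, and also for their homomorphisms to $\pi$. Apply Proposition \ref{diagrams} (2) to each possibility.
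\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Let $n=\dim M$. A degree-one map $M\to N$ with $\pi_1(N)\cong\pi$ lifts to a degree-one map from a connected $\pi$--cover of $M$ to the universal cover $\widetilde N$. The lift is surjective on homology, and $M$ has finitely many $\pi$--covers. So $H_*(\widetilde N;\Z)$ has a bounded number of generators. As $\widetilde N$ is simply connected, it has a CW model with one vertex and a bounded number of cells.

Apply Proposition \ref{summary} with $m=n$ and $c=2^{n+1}$. Here $G'$ is connected. By Theorem \ref{Curtis}, the map $G\to G/\gamma_cG'$ is an isomorphism on homotopy groups through degree $n$. Hence there are finitely many possibilities for $P_nN$.

Finally, an equivalence $P_nN\simeq P_nN'$ between two targets lifts to a map $N\to N'$, because $N$ has dimension $n$. This map is an isomorphism on $\pi_i$ for $i\leq n$. Both complexes have dimension $n$, so it is a homotopy equivalence by Whitehead's theorem.
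\end{proof}

\begin{proof}[Proof of Theorem \ref{main-nil}]
An infranilmanifold $N$ of dimension $n$ is regularly covered by a nilmanifold $\widehat N$, with deck group the holonomy group $\pi$. This group acts faithfully on $H^1(\widehat N;\Z)$, which has rank at most $n$. So there are finitely many possibilities for $\pi$. Being an iterated circle bundle, $\widehat N$ has a model with one vertex and $2^n$ cells. Its fundamental group has nilpotency class at most $n$.

Apply Proposition \ref{summary} with $m=1$ and $c=n+1$. The $1$--truncation determines
$$\pi_0(G/\gamma_cG')=\pi_1(N)/\gamma_c\pi_1(\widehat N)=\pi_1(N).$$
Infranilmanifolds with isomorphic fundamental groups are diffeomorphic \cite{LR}.
\end{proof}

For maps of arbitrary degree the torsion of the target is unbounded, so we first remove it.

\begin{lemma}\label{torsionfree}
A simply connected finite complex $N$ admits a rational homology equivalence $N\to K$, where $K$ is a finite complex with exactly $b_j(N)$ cells in each dimension $j$.
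\end{lemma}

\begin{proof}
The rationalization of $N$ has a model $Z_n\supset\dots\supset Z_1=\mathrm{pt}$, in which $Z_k$ is the mapping cone of a map from a wedge of $b_k(N)$ rational $(k-1)$--spheres to $Z_{k-1}$ \cite[Section 9]{FHT}. We claim that every map from a finite complex to $Z_k$ factors up to homotopy through a rational homology equivalence $K_k\to Z_k$, where $K_k$ has $b_j(N)$ cells in each dimension $j\leq k$ and no others.

A rational sphere is a mapping telescope of spheres. By compactness, the image of the map lies in the mapping cone of some $T\to Y$. Here $T$ is a wedge of $b_k(N)$ finite telescopes, hence homotopy equivalent to a wedge of spheres, and $Y$ is a finite subcomplex of $Z_{k-1}$. By induction the inclusion of $Y$ factors through some $K_{k-1}$, and a mapping cylinder makes the factorization strict. The mapping cone of $T\to K_{k-1}$ is then a model for $K_k$. The lemma is the case of the map $N\to Z_n$.
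\end{proof}

\begin{proof}[Proof of Theorem \ref{main-real}]
We may fix $n=\dim N\leq\dim X$. By Poincar\'e duality, $H^*(N;\Q)$ injects into $H^*(X;\Q)$. So the complex $K$ of Lemma \ref{torsionfree} has a bounded number of cells. It is a simply connected Poincar\'e complex over $\Q$, and its fundamental class comes from $H_n(X;\Q)$.

Take $\pi=1$, $m=n$ and $c=2^{n+1}$. Let $G$ be the model of $K$ from Lemma \ref{models}, and let $\fu$ be the simplicial Malcev Lie algebra of $G/\gamma_cG$. By Propositions \ref{splitting} and \ref{diagrams} (1), there are finitely many possibilities for the $n$--truncation of $\fu_\R$.

Quillen's Lie model of $K$ is the normalization of the simplicial Lie algebra of primitives in the completed group ring of $G$ \cite{Qu}. The algebra $\fu$ is the quotient of the latter by the $c$-th term of its lower central series, which has no homotopy in degrees at most $n$ \cite[Part I, Section 3]{Qu}. So the $n$--truncation of $\fu_\R$ determines the real Lie model of $P_nK$. It therefore determines the subalgebra of the real minimal model of $N$ generated in degrees at most $n$. The rest of the minimal model is obtained by killing all cohomology above degree $n$, and is thus determined up to isomorphism.
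\end{proof}

\section{Infinite fundamental groups}\label{Sec-infinite}

In this section we prove Theorem \ref{main} (2), by splitting a summand $S^4\times S^4$ off one manifold in infinitely many ways. Let $\pi$ be infinite and finitely presented, and put $\Lambda=\Z\pi$, with the involution $\bar g=g^{-1}$.

\subsection{The dominating manifold}
Let $B$ be the boundary of a regular neighborhood in $\R^9$ of a presentation complex of $\pi$. Then $\pi_1(B)=\pi$, and $H_4(B;\Lambda)=0$ by duality in the neighborhood.

Let $Q=G_2/\mathrm{SO}(4)$. This $8$--manifold is simply connected and has the rational homology of $\mathbb HP^2$. Moreover $H_4(Q;\Z)\cong\Z$, and the square of the nonzero class of $H^2(Q;\F_2)$ is nonzero on its generator \cite[Section 17]{BH}. Orient $Q$ so that the generator has self-intersection $1$. By the rational Hurewicz theorem, there is an even $q>0$ such that $q$ times the generator is spherical. Put
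$$M=B\,\#\,Q\,\#\,(2q+1)\,\mathbb HP^2\,\#\,(S^4\times S^4).$$
Then
$$H_4(\widetilde M;\Z)=V\oplus\Lambda e\oplus\Lambda f,\qquad V=\Lambda v_1\oplus\dots\oplus\Lambda v_{2q+2}.$$
Here $v_1$ comes from $Q$. For the equivariant intersection form $\langle\,,\rangle$, taken linear in the first variable, the $v_i$ are orthonormal and $e,f$ is a hyperbolic pair orthogonal to $V$. Every class $x$ with $\langle x,v_1\rangle\in q\Lambda$ is spherical.

\subsection{The targets}
Suppose that $\langle b,b\rangle=\langle a,b\rangle=0$ and $\langle a,a\rangle\in2\Lambda$. Then the Eichler transformation
$$\tau_{b,a}(x)=x+\langle x,b\rangle a-\langle x,a\rangle b-\tfrac12\langle x,b\rangle\langle a,a\rangle b$$
is an isometry. Given $z$ in the augmentation ideal of $\Lambda$, put
$$y=z(v_3+\dots+v_{2q+2}),\qquad T=\tau_{f,-v_1-v_2},\qquad \Psi=T^{-1}\tau_{e,y}T.$$
We have $\langle y,y\rangle=2qz\bar z$, and
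$$Tv_1=v_1+f,\quad \tau_{e,y}(v_1+f)=v_1+f+y-qz\bar ze,\quad T(v_1+y)=v_1+y+f.$$
Hence
\begin{equation}\label{congruence}
\Psi v_1\equiv v_1+y\pmod q.
\end{equation}

Consider the hyperbolic pair $e'=\Psi^{-1}e$, $f'=\Psi^{-1}f$. By \eqref{congruence}, both classes pair with $v_1$ into $q\Lambda$, so they are spherical. As $\Psi$ is the identity modulo the augmentation ideal, they have the same images as $e,f$ in $H_4(M;\Z)$. Thus $p_1(M)$ vanishes on them, and the tangent bundle of $M$ is trivial over the two spheres. By immersion theory, we can represent them by immersions with trivial normal bundle.

Wall's self-intersection number $\mu$ of either immersion satisfies $\mu+\bar\mu=0$. The map $\mu\mapsto\mu+\bar\mu$ is injective on $\Lambda/\{\nu-\bar\nu\}$, so $\mu=0$. By the Whitney trick \cite[Chapter 5]{Wa2}, the classes $e',f'$ are represented by framed embedded spheres that meet transversely in one point. This gives a decomposition
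$$M\cong N_z\,\#\,(S^4\times S^4).$$
So $M$ $1$--dominates $N_z$, and $\pi_1(N_z)=\pi$. The orthogonal complement of $e',f'$ is $H_4(\widetilde N_z;\Z)$, and we identify it with $V$ by means of $\Psi$.

\subsection{Proof of Theorem \ref{main} (2)}
The integer-valued intersection form on $H_4(\widetilde N_z;\Z)$ is a homotopy invariant of $N_z$ up to sign. Its vectors of square $\pm1$ are the $\pm gv_i$ with $g\in\pi$. They give a distinguished basis of $V/2V$. Write $|x|$ for the number of nonzero coordinates of an element of $V/2V$, or of $\F_2\pi$.

Let $L\subset V/2V$ be the subspace on which the squares of all classes in $H^2(\widetilde N_z;\F_2)$ vanish. In $\widetilde M$ the corresponding condition on a class $x$ is $\langle x,v_1\rangle\equiv0$ modulo $2$. The pinch map is an isomorphism on $H^2$ of the universal covers. So by \eqref{congruence}, $L$ is the orthogonal complement of $C=\F_2\pi\cdot(v_1+y)$. Since $\langle v_1+y,v_1+y\rangle\equiv1$ modulo $2$, we have $V/2V=C\oplus L$, and $C$ is in turn the orthogonal complement of $L$. Therefore
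$$w(N_z)=\min_{0\neq x\in C}|x|=\min_{0\neq\nu\in\F_2\pi}\big(|\nu|+2q\,|\nu z|\big)$$
is a homotopy invariant of $N_z$. We show that it is unbounded.

As $\pi$ is infinite, we can choose $g_1,g_2,\dots$ such that no $g_k$ has the form $g_ag_b^{-1}g_c$ with $a,b,c<k$. Then an element $g\neq1$ has at most two expressions $g_ig_j^{-1}$ with $i,j\leq 2l$, because the largest index that occurs in any of them must occur in all. So two distinct left translates of $\{g_1,\dots,g_{2l}\}$, or more precisely its translates by two distinct elements, share at most two points. For $z=\sum_{i=1}^{2l}(-1)^ig_i$ and $\nu\neq0$, it follows that $|\nu z|\geq2l-2(|\nu|-1)$. Hence $w(N_z)\geq l$. As $l$ is arbitrary, the manifolds $N_z$ have infinitely many homotopy types. \qed

\section{Conclusions}

A map of nonzero degree from a fixed manifold prevents a simply connected target from deforming, and a map of degree one controls its integral structure as well. For targets with prescribed fundamental group, finiteness holds in all dimensions exactly when the group is finite. Some questions are left open by our argument.

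\begin{question}
Can a closed manifold $1$--dominate closed manifolds with arbitrarily large finite fundamental groups?
\end{question}

This is impossible in dimension $3$ \cite{WZ}. Our variety $S$ depends on the group, so it gives no bound on the order.

\begin{question}
Does every closed manifold $1$--dominate only finitely many homotopy types of closed aspherical locally homogeneous manifolds?
\end{question}

The first case beyond Theorem \ref{main-nil} is that of solvmanifolds, where the finite group $\pi$ would have to be replaced by an algebraic torus.

\end{document}
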